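\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{theo}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{coro}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gp}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cu}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{On Artin's Conjecture for Quartic Forms over $\Q_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a quartic form in $17$ variables over $\Q_p$ has a nontrivial
zero whenever $p>6320$. The main tools are $p$-adic minimization, Bertini's
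theorem and the Weil bound.
\end{abstract}

\section{Introduction}

This paper concerns the existence of zeros of quartic forms over $p$-adic fields.

Let $K$ be a finite extension of $\Q_p$ whose residue field has $q$ elements.
A form over $K$ is \emph{anisotropic} if its only zero over $K$ is the trivial
one. Let $v_d(K)$ be the largest number of variables of an anisotropic form of
degree $d$ over $K$. If $N$ is the norm form of the unramified extension of
degree $d$, and $\pi$ is a uniformizer, then
\[
N(\mathbf{x}_0)+\pi N(\mathbf{x}_1)+\cdots+\pi^{d-1}N(\mathbf{x}_{d-1})
\]
is anisotropic, so $v_d(K)\geq d^2$. Artin conjectured that equality holds.
We study the case $d=4$; its history is recalled in Section \ref{motivation}.

\bigskip
\noindent\textbf{Artin's Conjecture for quartics:} {\em Every quartic form over
$K$ in at least $17$ variables has a nontrivial zero.}
\bigskip

The statement is false for $K=\Q_2$. By the Ax--Kochen theorem it is true for
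$\Q_p$ with $p$ large, but that theorem gives no usable bound for $p$.
Our main result supplies one.

\begin{theo}\label{maintheo}
Every quartic form over $K$ in at least $17$ variables has a nontrivial zero,
so that $v_4(K)=16$, in each of the following cases.
\begin{itemize}
\item[(i)] $K=\Q_p$ and $p>6320$.
\item[(ii)] $K$ is any finite extension of $\Q_p$, with $p\geq 17$ and $q>6320$.
\end{itemize}
\end{theo}

Part (i) is a special case of part (ii). We do not decide the conjecture for
$\Q_p$ when $3\leq p<6320$.

Marmon and Vishe \cite{MV} proved the Hasse principle for nonsingular quartic
forms over $\Q$ in at least $30$ variables. Hence we obtain the following.

\begin{coro}
A nonsingular quartic form over $\Q$ in at least $30$ variables has a nontrivial
rational zero if and only if it has one over $\mathbb{R}$ and over $\Q_p$ for
every $p<6320$.
\end{coro}

The paper is organized as follows. Section \ref{motivation} describes earlier
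work and the idea of the proof, and Section \ref{tools} collects the tools.
In Section \ref{sing} we study the singularities of certain intersections of at
most four quadrics over a finite field. Section \ref{quartics} treats quartic
forms on these varieties, in three cases. Section \ref{models} introduces the
$p$-adic models to which these results apply, and Section \ref{mainproof}
proves Theorem \ref{maintheo}.

\section{Background and Motivation}\label{motivation}

\subsection{Artin's conjecture in small degrees}

Lang \cite{Lang} proved the analogue of Artin's conjecture for $\F_q((t))$.
From this Ax and Kochen \cite{AK} deduced that for each $d$ there is a number
$p(d)$ such that $v_d(\Q_p)=d^2$ for $p>p(d)$. Brown \cite{Brown} showed that
one may take for $p(d)$ an explicit tower of exponentials, beginning with
five $2$'s.

Bounds of a practical size come from a different method, due to Lewis
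\cite{Lewis}, Birch and Lewis \cite{BL}, and Laxton and Lewis \cite{LL}.
One chooses a minimal integral model of the form, finds a nonsingular zero of
its reduction, and applies Hensel's lemma. Table \ref{known} lists what this
has given.

\begin{table}[!h]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Degree $d$ & Condition giving $v_d(K)=d^2$ & Proved by\\
\hline\hline
$2$ & None & Classical\\ \hline
$3$ & None & Demyanov ($p\neq3$), Lewis \cite{Lewis}\\ \hline
$5$ & $q>9$ & Dumke \cite{D5}, after \cite{LY,HB1}\\ \hline
$7$ & $q>883$ & Wooley \cite{W}\\ \hline
$11$ & $q>8053$ & Wooley \cite{W}\\ \hline
\end{tabular}
\end{center}
\caption{Degrees reached by the classical minimization method}\label{known}
\end{table}

These are the only degrees $d\geq2$ that are not sums of composite numbers.
In every other degree the reduction of a minimal model may have no nonsingular
zero, and the method breaks down; see \cite{HB1,HB3}.

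\subsection{Quartic forms}

The first such degree is $4$. It is also the degree of the first counterexample:
Terjanian \cite{T} found an anisotropic quartic form over $\Q_2$ in $18$
variables. Heath-Brown asks how small $p(d)$ can be taken
\cite[\S1]{HB1}, and whether there is a quartic counterexample with $p\neq2$
\cite[Question 3]{HB3}.

The results for quartics that avoid the Ax--Kochen theorem need many more than
$17$ variables. Dumke \cite{D4} showed that $3192$ variables suffice over every
$\Q_p$. Heath-Brown proved that $v_4(\Q_p)\leq120$ for $p\geq11$ \cite{HB1},
and that $v_4(\Q_p)\leq48$ for $p\geq271919$ \cite[Corollary 3]{HB2}.
Theorem \ref{maintheo} reaches the optimal value $16$, in a range of primes
larger than that of the last result.

\subsection{The idea of the proof}

The obstruction is that the reduction of a quartic $F$ can be $cQ^2$ or
$Q_1^2-\nu Q_2^2$, with quadratic forms of large rank and $\nu$ a nonsquare.
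We keep these quadratic forms as part of the model, in the spirit of MacLane's
key polynomials \cite{Mac}, and write
\[
F=c_1Q_1^2+\cdots+c_mQ_m^2+\pi^kG
\]
on a lattice $\Lambda$. If $F$ is anisotropic we can arrange that
$\sum c_iy_i^2$ is anisotropic too, so that $m\leq4$. We attach a cost to the
model, and show that $k$ can be increased by $1$ while the cost increases by at
most $4$. For an anisotropic form in $n$ variables the cost is at least
$nk/4-O(1)$, and so $n\leq16$.

The minimization of systems of quadratic forms goes back to Birch and Lewis and
to Schmidt \cite{Sch}. Definition \ref{minimized} is the condition of
Heath-Brown \cite{HB2}, from whom we also take the use of tangent spaces and of
Gauss sums in Section \ref{sing}. The device of cutting down to a curve in order
to apply the Weil bound is used in \cite{LY,W}.

\section{Background Results}\label{tools}

From now on $p\geq17$, $q>6320$ and $\F=\F_q$. Geometric objects are taken over
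an algebraic closure $\Fb$, and are called \emph{rational} if they are defined
over $\F$. A common zero of $c$ polynomials is \emph{nonsingular} if their
Jacobian matrix has rank $c$ there. We often use the fact that a nonzero
polynomial over $\Fb$, of degree less than $q$ in each variable, is nonzero at
some rational point.

\subsection{Background on quadratic forms}

We write $\ker u$ for the radical of a quadratic form $u$. Its codimension is
the rank $\rk u$.

\begin{lemma}\label{schur}
Let $\cu$ be a vector space of quadratic forms over $\Fb$ with maximal rank
$\rho$, and let $u\in\cu$ have rank $r$.
\begin{itemize}
\item[(i)] For $u'\in\cu$ and general $t$ we have
$\rk(u+tu')\geq r+\rk(u'|_{\ker u})$.
\item[(ii)] If $u$ lies on a subvariety of $\cu$ of pure dimension $D$ whose
members have rank at most $r$, then a $D$-dimensional subspace of $\cu$ vanishes
on $\ker u$. In particular, if $r=\rho$ then all of $\cu$ vanishes on $\ker u$.
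\item[(iii)] Every $\rho\times\rho$ minor, as a polynomial on $\cu$, vanishes at
$u$ to order at least $\rho-r$. The order is at least $2(\rho-r)$ if all of
$\cu$ vanishes on $\ker u$.
\end{itemize}
\end{lemma}

\begin{proof}
In a basis adapted to $\ker u$, the matrix of $u+u'$ has an invertible
$r\times r$ block for $u'$ near $0$. Its Schur complement $S(u')$ equals
$u'|_{\ker u}$ plus terms of order at least two in $u'$. We have
$\rk(u+u')=r+\rk S(u')$, which gives (i). In (ii), $S$ vanishes on the
subvariety near $u$, so its linear part vanishes on the tangent space. Finally,
the minors of size $\rho$ lie in the ideal generated by the minors of $S$ of
size $\rho-r$, which gives (iii).
\end{proof}

Let $\co$ be the ring of integers of $K$ and $v$ its normalized valuation.
Since $p$ is odd, every lattice in a quadratic space over $K$ has an orthogonal
basis \cite[\S92]{OM}. A diagonal form $\varphi=\sum c_iy_i^2$ has two residue
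forms over $\F$, made from the $c_i$ of even and of odd valuation. It is
anisotropic if and only if both residue forms are \cite[Chapter VI]{Lam}.
In that case each residue form has at most two variables, and
\begin{equation}\label{valphi}
v(\varphi(y))=\min_i\,\bigl(v(c_i)+2v(y_i)\bigr).
\end{equation}

\subsection{Background on instability and divisors}

We need the following two theorems.

\begin{theo}[Kempf {\cite[\S4]{Kempf}}]\label{kempf}
Let a connected reductive group act on an affine variety, all over a perfect
field $k$. Let $x$ be a $k$-point and $S$ a closed invariant $k$-subvariety.
If $S$ meets the closure of the orbit of $x$, then there is a one-parameter
subgroup $\lambda$ defined over $k$ such that $\lim_{t\to0}\lambda(t)x$ exists
and lies in $S$.
\end{theo}

\begin{theo}[Grothendieck {\cite[XI, 3.13]{SGA2}}]\label{paraf}
On the punctured spectrum of a complete intersection local ring of dimension at
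least $4$, every line bundle is trivial.
\end{theo}

Let $D$ be a Weil divisor on a normal complete intersection $X$, and let $T$ be
the closed set where $D$ is not locally principal. Applying Theorem \ref{paraf}
at the generic points of $T$, we see that every component of $T$ has codimension
at most $3$ in $X$.

\subsection{Background on curves and Bertini's theorem}

\begin{lemma}\label{tame}
Let $B\subset\gp^s$ be a reduced hypersurface of degree $b$ over $\Fb$, and let
$L$ be a line meeting $B$ in exactly $b$ distinct points. A connected finite
\'etale cover of $\gp^s\setminus B$ of degree at most $16$ remains connected
over $L\setminus B$.
\end{lemma}

\begin{proof}
The lines of this kind form an irreducible variety $T$. The punctured lines form
a family over $T$ which is the complement, in a $\gp^1$-bundle, of a divisor
that is finite and \'etale over $T$. Since $p\geq17$, the Galois closure of the
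cover has degree prime to $p$. By the specialization theorem for the
prime-to-$p$ fundamental group \cite[XIII, 2.9]{SGA1}, the number of components
of the restricted cover is the same for all geometric points of $T$. For a
general line it is $1$, by Bertini's theorem \cite[Th.\ 6.3]{J}.
\end{proof}

The next proposition is the source of the number $6320=80\cdot79$.

\begin{prop}\label{points}
Let $f_1,\ldots,f_c\in\F[x_1,\ldots,x_n]$ be a regular sequence of forms of
degrees $d_i\geq1$, with $0\leq c\leq n-2$. Put $\delta=\prod d_i$ and
$\sigma=\sum(d_i-1)$. Let $Z$ be an absolutely irreducible rational component of
their zero set which contains a nonsingular zero. Let $H$ be a rational form
that does not vanish identically on $Z$.
\begin{itemize}
\item[(a)] If $\delta\leq16$, $\sigma\leq5$ and $\delta\deg H\leq64$, then $Z$
contains a rational nonsingular zero at which $H\neq0$.
\item[(b)] If $\delta\leq8$, $\sigma\leq3$, $\deg H=4$ and $H$ is not a square
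in $\Fb(Z)$, then $Z$ contains a rational nonsingular zero at which $H$ is a
nonzero square in $\F$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a finite cover.} Put $s=n-c-1$ and fix a nonsingular zero
$z_0\in Z$. For linear forms $t_0,\ldots,t_s$ let $J$ be the Jacobian
determinant of $f_1,\ldots,f_c,t_0,\ldots,t_s$, a form of degree $\sigma$.
The product of $J(z_0)$ with the resultant of these $n$ forms is a nonzero
polynomial in the coefficients of the $t_i$, of degree at most $17$ in each.
Choose rational $t_i$ for which it is nonzero. Then $A=\F[x]/(f_1,\ldots,f_c)$
is a free graded module over $P=\F[t_0,\ldots,t_s]$, and the degrees of a basis
have generating function $\prod(1+T+\cdots+T^{d_i-1})$.

In case (b) we replace $A$ by $A[y]/(y^2-H)$ with $\deg y=2$, and $Z$ by its
preimage, which is absolutely irreducible. We also replace $J$ by $yJ$, $\delta$
by $2\delta$, $\sigma$ by $\sigma+2$, and finally $H$ by $1$.

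In both cases $A$ now has a $P$-basis of $\delta\leq16$ elements, whose degrees
$0=e_1<e_2\leq\cdots\leq e_\delta$ have sum $\delta\sigma/2$, with
$\sigma\leq5$. The map $\Spec A\to\Spec P$ is \'etale where $J\neq0$. We must
find a rational point of $Z$ with $JH\neq0$.

Let $\Delta,\Delta_1\in P$ be the norms of $J$ and $H$ from $\F(Z)$. They are
nonzero forms of degrees at most $80$ and $64$. We have $J\neq0$ at the points
of $Z$ above $\Delta\neq0$, and $H\neq0$ at those above $\Delta_1\neq0$.
Choose a rational reduced hypersurface $B=\{E=0\}\subset\gp^s$ of degree $b$,
with $2\leq b\leq80$, that contains $\{\Delta=0\}$. The projectivization of $Z$
is a geometrically connected \'etale cover of $\gp^s\setminus B$, of degree at
most $16$.

\emph{Step 2: a transversal line.} For each irreducible factor $E_i$ of $E$ over
$\Fb$, the directions $a$ with $\partial_aE_i=0$ form a proper subspace. Since
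$q>80+64+80$, there is a rational vector $a$ outside these subspaces with
$E(a)\Delta_1(a)\neq0$. Then $E(\lambda a+z)$ is a separable polynomial in
$\lambda$ over $\F(z)$, with leading coefficient $E(a)$. Its discriminant is a
nonzero form in $z$ of degree $b(b-1)\leq6320<q$, so it is nonzero at some
rational $z$. The line $L$ through $a$ and $z$ meets $B$ in $b$ distinct points,
and $\Delta_1$ does not vanish on all of $L$.

\emph{Step 3: the Weil bound.} By Lemma \ref{tame}, the cover of $L\setminus B$
is an absolutely irreducible curve. Let $C$ be its smooth projective model and
$g$ its genus. Let $Y$ be the preimage of $L$ in $\Proj A$. The finite map
$\nu:C\to Y$ is an open immersion above $L\setminus B$, so the cokernel of
$\co_Y\to\nu_*\co_C$ has finite support. Hence $H^1(Y,\co_Y)$ maps onto
$H^1(C,\co_C)$. The direct image of $\co_Y$ on $L$ is $\bigoplus\co_L(-e_j)$, so
\[
g\leq\sum_{j\geq2}(e_j-1)=\frac{\delta(\sigma-2)}{2}+1\leq25.
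\]
For $q\geq6321$ the Weil bound gives
\[
\#C(\F)\geq q+1-50\sqrt q>2304=16(80+64).
\]
So some rational point of $C$ lies above $E\Delta_1\neq0$. It gives a rational
point of $Z$ with $JH\neq0$.
\end{proof}

\section{Singularities of Intersections of Quadrics}\label{sing}

Let $Q_1,\ldots,Q_m$ be rational quadratic forms on $V=\Fb^{\,n}$, where $n=17$
and $0\leq m\leq4$.

\begin{defn}\label{minimized}
The system is \emph{minimized} if the following holds. Whenever $U\subseteq\F^m$
is a subspace of dimension $j\geq1$, and $\sum u_iQ_i$ vanishes on a rational
subspace of codimension $w$ for all $(u_i)\in U$, we have $w>2j$.
\end{defn}

{\bf In this section and the next the system is minimized.} In particular the
$Q_i$ are linearly independent. We write $\cu$ for their span over $\Fb$, $\rho$
for its maximal rank, $I$ for the ideal they generate, and $X\subseteq V$ for
the affine scheme they define. The set $\Sing X$ of singular zeros is the
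intersection of $X$ with the union of the spaces $\ker u$, $0\neq u\in\cu$.

The definition involves only rational subspaces. Our aim is to deduce from it
that $X$ is integral over $\Fb$, and normal when $m\leq3$.

\subsection{Members of small rank}

\begin{lemma}\label{rational}
\begin{itemize}
\item[(i)] A rational subspace of $\cu$ of dimension $j\geq1$ has maximal rank at
least $2j+1$, and this rank is attained by a rational member.
\item[(ii)] A nonzero rational member has rank at least $4$.
\item[(iii)] If a rational member $u$ lies on a subvariety of $\cu$ of pure
dimension $D\geq1$ whose members have rank at most $\rk u$, then $\rk u>2D$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (iii) follows from Lemma \ref{schur}(ii), because $\ker u$ is rational.
The maximal rank in (i) is attained rationally since the minors have degree less
than $q$, and then (iii) applies. A rational form of rank at most $3$ vanishes on
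a rational subspace of codimension at most $2$, because a conic over $\F$ has a
point. This gives (ii).
\end{proof}

For subspaces that need not be rational we have a weaker inequality.

\begin{lemma}\label{geom}
Let $0\neq u\in\cu$, and let $N\subseteq\ker u$ be any subspace, of codimension
$w$ in $V$. If the members that vanish on $N$ form a space of dimension $j$, then
$w\geq j+2$. In particular $\rk u\geq3$.
\end{lemma}

\begin{proof}
Give coordinates $x_1,\ldots,x_n$ integer weights $\alpha_i\geq0$, not all zero.
The weight of a form is the least weight of a monomial occurring in it. This
filters $\cu$; let $\beta_1,\ldots,\beta_m$ be the weights of a basis adapted to
the filtration. Call the weighted coordinates \emph{bad} if
$\sum\beta_i\geq\sum\alpha_i$.

Suppose that $w\leq j+1$. Give weight $1$ to $w$ coordinates defining $N$, and
weight $0$ to the others. Then $u$ has weight $2$, and the members vanishing on
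$N$ have weight at least $1$. So $\sum\beta_i\geq j+1\geq w$, and these
coordinates are bad.

Let $E=V^*$, and let $GL(E)$ act on
\[
\Bigl(\textstyle\bigwedge^m\mathrm{Sym}^2E\otimes(\det E)^{-1}\Bigr)
\oplus\mathrm{End}(E),
\]
by left multiplication on the second summand. Consider the rational point
$\xi=(Q_1\wedge\cdots\wedge Q_m,\mathrm{id})$, and the invariant subvariety $S$
on which the second component is not invertible. The lowest weight occurring in
$Q_1\wedge\cdots\wedge Q_m$ is $\sum\beta_i$. So the one-parameter subgroup
$x_i\mapsto t^{\alpha_i}x_i$ takes $\xi$ to a limit in $S$ exactly when the
$\alpha_i$ are nonnegative, not all zero, and bad. By Theorem \ref{kempf} there
are bad weighted coordinates that are rational.

Use these, and for real $t\geq0$ put $w(t)=\#\{i:\alpha_i>t\}$ and
$j(t)=\#\{i:\beta_i>2t\}$. Every member of weight greater than $2t$ vanishes on
the subspace where $x_i=0$ for all $i$ with $\alpha_i>t$. As the system is
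minimized, $w(t)\geq2j(t)$, with strict inequality when $w(t)>0$. Therefore
\[
\sum\alpha_i=\int_0^\infty w(t)\,dt>\int_0^\infty2j(t)\,dt=\sum\beta_i,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{dimension}
The general member of an irreducible cone in $\cu$ of dimension $D\geq1$ has rank
at least $2D+1$.
\end{lemma}

\begin{proof}
The case $D=1$ is Lemma \ref{geom}, and the case $D=m$ is Lemma
\ref{rational}(i). Two cases remain, and we treat them in $\gp(\cu)$.

\medskip
\emph{Surfaces, when $m=4$.} Suppose that an irreducible surface $\Theta$ has
maximal rank at most $6$. We have $\rho\geq9$. By Lemma \ref{schur}(iii), the
union of $\Theta$ and its Galois conjugates has degree at most
$\rho/(\rho-6)\leq3$.

If $\Theta$ is rational, apply Proposition \ref{points}(a) with $H$ a minor. It
gives a rational point at which the maximal rank of $\Theta$ is attained. This
contradicts Lemma \ref{rational}(iii).

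So $\Theta$ is one of two or three conjugate planes. For a rational member $u$,
let $N(u)\subseteq\ker u$ be the common radical of the restrictions of all
members to $\ker u$. This is a rational subspace on which $\cu$ vanishes, so its
codimension in $V$ is at least $9$. If $u$ has rank $r$ and lies on all the
planes, then by Lemma \ref{schur}(i) each member of each plane has rank at most
$6-r$ on $\ker u$.

Suppose that the planes contain a common line. It is rational, and we take a
rational $u$ on it of maximal rank $r\geq5$. The members of the line vanish on
$\ker u$. Together with one member from each of two planes they span $\cu$. So
$N(u)$ has codimension at most $r+2(6-r)\leq7$, which is impossible.

Otherwise three planes meet in a single point $u$, which is rational and has rank
$r\geq4$. Choose $u_1,u_2,u_3$ on the three lines of intersection so that
$u,u_1,u_2,u_3$ span $\cu$. Let $L_i$ be the smallest space of linear forms on
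$\ker u$ in which $u_i|_{\ker u}$ can be written. Then $\dim L_i\leq6-r$, and
$N(u)$ has codimension $r+\dim(L_1+L_2+L_3)$. This is at most $8$ unless $r=4$
and some $L_i$, say $L_1$, has dimension $2$. In that case, for $i=2,3$, all
combinations of $u_1$ and $u_i$ have rank at most $2$ on $\ker u$. So $u_i$
vanishes on the subspace of $\ker u$ defined by $L_1$. Hence $u_i|_{\ker u}$ is
zero or has a linear factor in $L_1$, and $\dim(L_1+L_i)\leq3$. Thus
$\dim(L_1+L_2+L_3)\leq4$, and the codimension is again at most $8$. This is a
contradiction.

\medskip
\emph{Curves, when $m=3$ or $4$.} By what we have shown, the locus of rank at
most $4$ has dimension at most $1$. Suppose that the union $\Theta$ of its
one-dimensional components is not empty. It is defined over $\F$. By Lemma
\ref{rational}(ii) and (iii) it has no rational point, so it is not a line.

If $\Theta$ lies in a plane, that plane is unique, hence rational, and has
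maximal rank $\rho'\geq7$. Then $\deg\Theta\leq\rho'/(\rho'-4)<3$ by Lemma
\ref{schur}(iii). So $\Theta$ has a rational point by Chevalley's theorem, a
contradiction.

Thus $m=4$ and $\Theta$ spans $\gp^3$. Let $C_1,C_2$ be components of $\Theta$,
possibly equal, and let $\Sigma$ be their join. Members of $\Sigma$ have rank at
most $8<\rho$, so $\dim\Sigma\leq2$. If $\Sigma$ is a surface, it is a cone with
vertex at a general point of $C_1$, and also at a general point of $C_2$. The
vertices of $\Sigma$ form a linear space, which therefore contains $\Sigma$. So
$C_1$ and $C_2$ are always coplanar. Since $\Theta$ is not planar, it must be a
union of concurrent lines. Their common point is rational, which is again a
contradiction.
\end{proof}

\subsection{Irreducibility and normality}

\begin{prop}\label{normal}
The scheme $X$ is an integral complete intersection of codimension $m$ over
$\Fb$. If $m\leq3$ it is normal.
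\end{prop}

\begin{proof}
Let $\F'$ be a finite extension of $\F$, with $q'$ elements and a nontrivial
additive character $\psi$. Then
\[
\#X(\F')=q'^{\,-m}\sum_{u\in\cu(\F')}\ \sum_{x\in V(\F')}\psi(u(x)),
\]
and the inner sum has absolute value $q'^{\,n-(\rk u)/2}$. By Lemma
\ref{dimension} there are $O(q'^{\,(r-1)/2})$ members of rank $r\geq1$. Hence
$\#X(\F')=q'^{\,n-m}(1+O(q'^{\,-1/2}))$. By the Lang--Weil estimate \cite{LW},
$X$ has dimension $n-m$ and exactly one component of that dimension. No component
has smaller dimension, so $X$ is an irreducible complete intersection.

We claim that $\Sing X$ has codimension at least $\min(m+2,5)$ in $V$. Since $X$
is Cohen--Macaulay, the proposition will follow from Serre's criteria.

Suppose that a component $S$ of $\Sing X$ has codimension $s\leq\min(m+1,4)$.
Choose a component of
\[
\{([u],x)\in\gp(\cu)\times S: x\in\ker u\}
\]
that maps onto $S$. Let $\Theta$ be its image in $\gp(\cu)$, of dimension $D-1$,
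and let $r$ be the rank of a general member of $\Theta$. The general fibre over
$\Theta$ lies in $X\cap\ker u$, and has codimension at most $s+D-1$ in $V$. So
\[
2D+1\leq r\leq s+D-1,
\]
and therefore $D\leq s-2\leq2$.

Let $D=1$. Then $S\subseteq\ker u$ for a single $u$, and $3\leq r\leq s$. If $S$
is linear, all $m$ forms vanish on a subspace of $\ker u$ of codimension at most
$m+1$. This contradicts Lemma \ref{geom}. Otherwise $r=3$, $s=4$, $m\geq3$, and
$S$ is a nonlinear hypersurface in $\ker u$. The restrictions of the members to
$\ker u$ are then proportional. So a space of dimension $m-1\geq2$ vanishes on
$\ker u$, which also contradicts Lemma \ref{geom}.

Let $D=2$. Then $s=4$, $r=5$, and $\ker u\subseteq X$ for general $u\in\Theta$,
hence for every $u\in\Theta$ of rank $5$. Lemma \ref{geom} gives $m\leq3$, so
$m=3$ and $\rho\geq7$. By Lemma \ref{schur}(iii), a nonzero minor of degree
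$\rho$ vanishes to order at least $2(\rho-5)>\rho/2$ along the plane curve
$\Theta$ and along its conjugates. Thus $\Theta$ is a rational line. It has a
rational member $u$ of rank $5$, and all three forms vanish on $\ker u$. This
contradicts Definition \ref{minimized}.
\end{proof}

\section{Quartic Forms on Intersections of Quadrics}\label{quartics}

Let $G$ be a rational quartic form on $V$, and put $A=\Fb[x]/I$. We describe $G$
under three hypotheses, which will correspond to the three cases of Section
\ref{mainproof}.

\subsection{Case (A): $m\leq4$}

\begin{prop}\label{caseA}
If $G$ vanishes at every rational nonsingular zero of $Q_1,\ldots,Q_m$, then
$G\in I$. In particular these zeros span $\F^n$.
\end{prop}

\begin{proof}
The first statement follows from Propositions \ref{normal} and \ref{points}(a).
If a rational linear form $\ell$ vanishes at all these zeros, then
$\ell^4\in I$. As $I$ is prime and contains no nonzero linear form, $\ell=0$.
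\end{proof}

\subsection{Case (B): $m\leq3$}

\begin{prop}\label{caseB}
Let $m\leq3$ and $\gamma\in\F^*$. Suppose that $\gamma t^2+G(x)\neq0$ for all
$t\in\F^*$ and all rational nonsingular zeros $x$ of $Q_1,\ldots,Q_m$. Then
either $G\in I$, or $G\equiv\gamma'R^2\pmod I$, where $R$ is a rational quadratic
form and $\gamma t^2+\gamma't'^2$ is anisotropic over $\F$.
\end{prop}

\begin{proof}
Assume $G\notin I$. By hypothesis, $-\gamma G$ is never a nonzero square at a
rational nonsingular zero. By Proposition \ref{points}(b), $G$ is a square in
$\Fb(X)$. Since $A$ is a normal graded domain, $G=R_0^2$ with $R_0\in A$
homogeneous of degree $2$. Frobenius sends $R_0$ to $\pm R_0$, so $R_0$ is
proportional to a rational form $R$, and $G\equiv\gamma'R^2$ with
$\gamma'\in\F^*$. By Proposition \ref{caseA}, $G$ is nonzero at some rational
nonsingular zero. Hence $-\gamma\gamma'$ is not a square.
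\end{proof}

\subsection{Case (C): $m\leq2$}

\begin{prop}\label{caseC}
Let $m\leq2$, and suppose that $Q_1,\ldots,Q_m,G$ have no rational nonsingular
common zero. Then one of the following holds.
\begin{itemize}
\item[(1)] $G\equiv\sum_{l=1}^s\gamma'_lR_l^2\pmod I$, where $0\leq s\leq2$, the
$R_l$ are rational quadratic forms, and $\sum\gamma'_lt_l^2$ is anisotropic over
$\F$.
\item[(2)] There is a rational subspace $N\subseteq V$ of codimension $w$, on
which a rational subspace of $\cu$ of dimension $j\geq0$ vanishes, such that
$w\leq2j+4$ and $G$ vanishes at every point of $X\cap N$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume $G\notin I$. Consider the divisor of $G$ on the normal cone $X$.

\medskip
\emph{First suppose that all its components are principal.} Then $G$ is a product
of homogeneous prime elements of $A$. If one of them is a linear form, it has at
most four conjugates up to scalars. Their common zeros form a rational subspace
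$N$ of codimension at most $4$, and (2) holds with $j=0$.

No component $Z$ can be both rational and of multiplicity one. Otherwise the
scheme defined by $Q_1,\ldots,Q_m,G$ would be reduced, hence smooth, at a general
point of $Z$. Proposition \ref{points}(a), with $\delta=2^{m+2}$, $\sigma=m+3$
and $H=1$, would then give a rational nonsingular zero.

So if there is no linear factor, $G$ is a product of two quadratic primes, which
are either proportional or conjugate over $\F_{q^2}$. Accordingly
$G\equiv\gamma'R^2$ or $G\equiv\gamma'(R_1^2-\nu R_2^2)$ with $\nu$ a nonsquare,
and (1) holds.

\medskip
\emph{Now suppose that a component $D$ is not principal.} Then $m\geq1$. Let
$T\subseteq D\cap\Sing X$ be the set where $D$ is not locally principal. Since
$D$ is a cone, $T$ contains the origin. Let $N_0$ be the common radical of $\cu$,
a rational subspace, and let $w_0$ be its codimension. We have
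$X\cong X'\times N_0$, and every divisor class on $X$ comes from $X'$. So $T$ is
invariant under translation by $N_0$, and $N_0\subseteq T$. Thus $G$ vanishes on
$N_0$. If $w_0\leq2m+4$, then (2) holds with $N=N_0$ and $j=m$.

Assume $w_0>2m+4$, and let $S$ be a component of $T$. By Theorem \ref{paraf}, $S$
has codimension at most $m+3$ in $V$. For $m=1$ this is impossible, since
$\Sing X=N_0$. So $m=2$, $w_0\geq9$, and $S$ has codimension at most $5$.

Take two independent rational members $u,u'$ of rank $\rho$. Each vanishes on the
radical of the other, so both vanish on $\ker u+\ker u'$. This space has
codimension $2\rho-w_0$, which must exceed $4$. Hence $\rho\geq7$. The radicals
of the members of rank $\rho$ therefore sweep out a set of codimension at least
$6$. It follows that $S\subseteq\ker u$ for one of the finitely many members $u$
of smaller rank, counted up to scalars, and that $\rk u\leq5$.

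Suppose that $u$ is not proportional to a rational member. Then $u$ and a
conjugate $u'$ span $\cu$, so $w_0\leq2\rk u$. Thus $\rk u=5$ and $S=\ker u$, and
both $\ker u$ and $\ker u'$ lie in $X$. Then $u$ vanishes on $\ker u+\ker u'$,
which has codimension $10-w_0\leq1$. This is impossible for a form of rank $5$.

So we may take $u$ rational, of rank $4$ or $5$. If the rank is $5$, then
$S=\ker u$, and (2) holds with $N=S$, $w=5$, $j=2$. If the rank is $4$, then
$\ker u\not\subseteq X$ because the system is minimized. So $X\cap\ker u$ is a
quadric hypersurface in $\ker u$, and $S$ is one of its components. If $S$ is a
rational hyperplane of $\ker u$, we again take $N=S$, $w=5$, $j=2$. Otherwise $S$
and its conjugates cover $X\cap\ker u$. As $G$ is rational it vanishes on all of
them, and we take $N=\ker u$, $w=4$, $j=1$.
\end{proof}

\section{Models of a Quartic Form}\label{models}

Let $F$ be a quartic form in $17$ variables with coefficients in $\co$, and put
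$\Lambda_0=\co^{17}$. A form is \emph{integral} on a lattice $\Lambda$ if it has
coefficients in $\co$ with respect to a basis of $\Lambda$. A bar then denotes
its reduction, a form on $\Lambda/\pi\Lambda\cong\F^{17}$. We write
$\ell(\Lambda_0/\Lambda)$ for the length of the $\co$-module $\Lambda_0/\Lambda$.

\begin{defn}
A \emph{model of level $k$} consists of a lattice $\Lambda\subseteq\Lambda_0$ of
rank $17$ and an identity
\[
F=\sum_{i=1}^mc_iQ_i^2+\pi^kG\qquad(m\geq0).
\]
Here the quadratic forms $Q_i$ and the quartic form $G$ are integral on
$\Lambda$, the form $\varphi=\sum c_iy_i^2$ is anisotropic over $K$, and
$v(c_i)<k$ for all $i$. Put
\[
a_i=\left\lceil\frac{k-v(c_i)}{2}\right\rceil\geq1 .
\]
The \emph{depth} of the model is $a=\sum a_i$, and its \emph{cost} is
$\ell(\Lambda_0/\Lambda)+2a$.
\end{defn}

We call the index $i$ \emph{active} if $v(c_i)\equiv k\pmod2$. In that case
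$c_i=\pi^{k-2a_i}\gamma_i$ with $\gamma_i$ a unit. Let $e$ be the number of
active indices, and put
\[
\varphi_0(t)=\sum_{i\ \mathrm{active}}\overline{\gamma}_it_i^2 .
\]
This is one of the residue forms of $\varphi$. So it is anisotropic, $e\leq2$,
and $m\leq e+2$.

A model is \emph{minimized} if $\overline{Q}_1,\ldots,\overline{Q}_m$ is a
minimized system. It is \emph{null} if $e=0$ and $\overline{G}$ vanishes at every
rational common zero of the $\overline{Q}_i$.

\subsection{Passing to a sublattice}

\begin{lemma}\label{restrict}
Consider a model of level $k$, depth $a$ and cost $c$. Let
$N\subseteq\Lambda/\pi\Lambda$ be a subspace of codimension $w$, and let
$U\subseteq\F^m$ be a subspace of dimension $j\geq0$ such that
$\sum u_i\overline{Q}_i$ vanishes on $N$ for all $(u_i)\in U$. Then there is a
model of level $k$, depth $a-j$ and cost $c+w-2j$.

If moreover $e=0$, and $\overline{G}$ vanishes at every common zero of the
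$\overline{Q}_i$ in $N$, then the new model is null.
\end{lemma}

\begin{proof}
Let $\Lambda'\subseteq\Lambda$ be the preimage of $N$, and put
\[
M=\Bigl\{y\in\co^m:\sum u_i\overline{y}_i=0\ \text{for all }(u_i)\in U\Bigr\},
\qquad M_k=\{y\in K^m:v(\varphi(y))\geq k\}.
\]
The map $Q=(Q_1,\ldots,Q_m)$ sends $\Lambda'$ into $M$. By (\ref{valphi}) we have
$M_k=\bigoplus\pi^{a_i}\co$. So $M_k\subseteq\pi\co^m\subseteq M$, and $M/M_k$
has length $a-j$.

Choose a basis of $M$ that is orthogonal for $\varphi$. In the corresponding
coordinates $\varphi=\sum c_i'y_i'^2$, and the components $Q_i'$ of $Q$ are
integral on $\Lambda'$. Applying (\ref{valphi}) in these coordinates, we see that
the numbers $a_i'=\lceil(k-v(c_i'))/2\rceil$ are nonnegative and have sum $a-j$.
If $a_i'=0$ then $v(c_i')\geq k$, and we move the term $c_i'Q_i'^2$ into
$\pi^kG$. The result is a model on $\Lambda'$ with the stated depth and cost.

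Suppose that $e=0$. By (\ref{valphi}) no nonzero value of $\varphi$ has valuation
congruent to $k$ modulo $2$. So the new model has no active index, and the terms
that we moved are divisible by $\pi^{k+1}$. Thus the new quartic is congruent to
$G$ modulo $\pi$ on $\Lambda'$. Let $x\in\Lambda'$ satisfy
$Q_i'(x)\equiv0\pmod\pi$ for all the indices that remain. Then
$Q(x)\in\pi M+M_k\subseteq\pi\co^m$. So the image of $x$ in $\Lambda/\pi\Lambda$
is a common zero of the $\overline{Q}_i$ in $N$, and $G(x)\equiv0\pmod\pi$.
\end{proof}

\begin{coro}\label{minimize}
Every model can be replaced by a minimized model of the same level and no greater
cost. If the first model is null, the second can be taken null.
\end{coro}

\begin{proof}
If the model is not minimized, apply Lemma \ref{restrict} with $j\geq1$ and
$w\leq2j$. The cost does not increase and the depth decreases, so the process
stops.
\end{proof}

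\subsection{Raising the level}

\begin{lemma}\label{raise}
Consider a model of level $k$ and cost $c$. Suppose that
\[
\overline{G}\equiv\sum_{l=1}^s\overline{\gamma}'_l\,\overline{R}_l^{\,2}
\pmod{\overline{Q}_1,\ldots,\overline{Q}_m},
\]
where the $R_l$ are integral quadratic forms, the $\gamma_l'$ are units, and
$\varphi_0(t)+\sum\overline{\gamma}'_lt_l'^2$ is anisotropic over $\F$. Then
there is a model of level $k+1$ and cost $c+2(e+s)\leq c+4$.
\end{lemma}

\begin{proof}
Write $G=\sum Q_iS_i+\sum\gamma'_lR_l^2+\pi G_1$, with forms $S_i$ and $G_1$
integral on $\Lambda$. Completing squares gives
\[
F=\sum_ic_i\Bigl(Q_i+\frac{\pi^k}{2c_i}S_i\Bigr)^2+\sum_l\pi^k\gamma'_lR_l^2
+\pi^{k+1}\Bigl(G_1-\sum_i\frac{\pi^{k-1}}{4c_i}S_i^2\Bigr).
\]
Since $v(c_i)<k$, the forms in parentheses are integral. The diagonal form with
coefficients $c_i$ and $\pi^k\gamma'_l$ has anisotropic residue forms, so this is
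a model of level $k+1$. The number $a_i$ goes up by $1$ for each index that was
active, and is unchanged for the others. Each new index contributes $1$. Finally
$e+s\leq2$, because an anisotropic quadratic form over $\F$ has at most two
variables.
\end{proof}

\subsection{Lifting zeros}

\begin{lemma}\label{hensel}
Consider a model, a rational nonsingular zero $\overline{x}$ of the
$\overline{Q}_i$, and $\overline{t}\in\F^e$ with
$\varphi_0(\overline{t})+\overline{G}(\overline{x})=0$. Suppose that
$\overline{t}\neq0$, or that $\overline{x}$ is a nonsingular zero of
$\overline{Q}_1,\ldots,\overline{Q}_m,\overline{G}$. Then $F$ has a nontrivial
zero over $K$.
\end{lemma}

\begin{proof}
Consider the $m+1$ equations in $(x,t)\in\Lambda\times\co^e$
\begin{gather*}
Q_i(x)=\pi^{a_i}t_i\quad(i\ \text{active}),\qquad
Q_i(x)=0\quad(i\ \text{not active}),\\
\sum_{i\ \mathrm{active}}\gamma_it_i^2+G(x)=0 .
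\end{gather*}
Since $a_i\geq1$, the pair $(\overline{x},\overline{t})$ is a nonsingular
solution of their reduction. By Hensel's lemma it lifts to a solution $(x,t)$,
and
\[
F(x)=\pi^k\Bigl(\sum_{i\ \mathrm{active}}\gamma_it_i^2+G(x)\Bigr)=0 .
\]
In either case $\overline{x}$ is a nonsingular zero of a nonempty system of forms
of degree at least $2$, so $x\neq0$.
\end{proof}

\section{Proof of the Main Theorem}\label{mainproof}

Suppose that Theorem \ref{maintheo}(ii) is false. After setting variables equal
to zero and scaling, we have an anisotropic quartic form $F$ in $17$ variables
with coefficients in $\co$.

\begin{prop}\label{allk}
For every $k\geq0$, the form $F$ has a minimized model of level $k$ and cost at
most $4k$.
\end{prop}

\begin{proof}
For $k=0$ take $\Lambda=\Lambda_0$, $m=0$ and $G=F$. Suppose that we have a
minimized model of level $k$ and cost $c$. By Corollary \ref{minimize} it is
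enough to find a model of level $k+1$ and cost at most $c+4$. We distinguish
three cases.

\medskip
\emph{Case (A): $e=2$.} Here $m\leq4$, and $\varphi_0$ represents every element
of $\F^*$. By Lemma \ref{hensel}, $\overline{G}$ vanishes at every rational
nonsingular zero of the $\overline{Q}_i$. By Proposition \ref{caseA} it lies in
the ideal that they generate. Apply Lemma \ref{raise} with $s=0$.

\medskip
\emph{Case (B): $e=1$.} Here $m\leq3$ and $\varphi_0=\gamma t^2$. By Lemma
\ref{hensel} the hypothesis of Proposition \ref{caseB} holds. Its conclusion
allows us to apply Lemma \ref{raise} with $s\leq1$.

\medskip
\emph{Case (C): $e=0$.} Here $m\leq2$, and by Lemma \ref{hensel} the hypothesis
of Proposition \ref{caseC} holds. If alternative (1) occurs, apply Lemma
\ref{raise}. If alternative (2) occurs, Lemma \ref{restrict} gives a null model
of level $k$ and cost at most $c+4$. By Corollary \ref{minimize} we may take it
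minimized. By Proposition \ref{caseA}, the reduction of its quartic lies in the
ideal of its reduced quadratic forms. Now Lemma \ref{raise}, with $e=s=0$, raises
the level without changing the cost.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheo}]
The set $\Lambda_0\setminus\pi\Lambda_0$ is compact and $F$ does not vanish on
it. So there is a constant $C$ with $v(F(x))\leq C$ on this set. By homogeneity,
\begin{equation}\label{deep}
v(F(x))\geq k\quad\Longrightarrow\quad
x\in\pi^{\lceil(k-C)/4\rceil}\Lambda_0 .
\end{equation}

Take the model of level $k$ given by Proposition \ref{allk}. By Hensel's lemma,
each rational nonsingular zero of the $\overline{Q}_i$ lifts to a common zero
$x\in\Lambda$ of the $Q_i$. For such a vector $F(x)=\pi^kG(x)$, so (\ref{deep})
applies. These vectors generate $\Lambda$, by Proposition \ref{caseA} and
Nakayama's lemma. Hence $\Lambda\subseteq\pi^{\lceil(k-C)/4\rceil}\Lambda_0$, and
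\[
\frac{17(k-C)}{4}\leq\ell(\Lambda_0/\Lambda)\leq4k .
\]
This is false for $k>17C$, and the contradiction proves the theorem.
\end{proof}

\begin{remark}
The hypothesis $p\geq17$ is used only in the proof of Proposition \ref{points},
through Lemma \ref{tame}. For $n\leq17$ and any odd $p$, that proposition follows
from the Lang--Weil estimate once $q$ exceeds an absolute constant. So there is
an absolute constant $q_0$ such that $v_4(K)=16$ whenever $q$ is odd and $q>q_0$.
\end{remark}

\begin{remark}
Substituting four quadratic forms into an anisotropic quaternary quadratic form
gives a quartic with the same zeros. An extension of Theorem \ref{maintheo} to
all odd primes would therefore include Artin's conjecture for systems of four
quadratic forms over those fields.
\end{remark}

\end{document}
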